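\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{propo}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{rema}[lem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ep{\varepsilon}

\title[A half-space theorem in every dimension]{One-sided phase transitions for fractional Laplacians: a half-space theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $(-\Delta)^su+G'(u)=0$ in $\R^n$, where $s\in(0,1]$ and $G$ is a balanced, nondegenerate double-well potential. We prove that a solution which stays close to one of the wells in a half-space is either constant or a one-dimensional layer. This holds for every $n$ and every $s$. Nothing is assumed in the opposite half-space, and we need no monotonicity, stability, or energy bound. Thus Gibbons' conjecture remains true when one of its two limit conditions is removed.

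For $s=1$ it follows that a nonconstant solution of the Allen--Cahn equation whose zero set lies in a half-space is one-dimensional. Hamel, Liu, Sicbaldi, Wang, and Wei proved this for $n\le3$ and left the case $n\ge4$ open. The corresponding statement for minimal hypersurfaces is false when $n\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the one-dimensional symmetry of solutions of
\begin{equation}\label{eq}
(-\Delta)^su+G'(u)=0,\qquad |u|\le1\qquad\text{in }\R^n ,
\end{equation}
where $s\in(0,1]$. For $s<1$,
$$
(-\Delta)^su(x)=\mathrm{P.V.}\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\,dy,\qquad K(x)=C_{n,s}|x|^{-n-2s}.
$$
The potential $G\in C^\infty([-1,1])$ satisfies
\begin{equation}\label{G}
G>0\ \text{ in }(-1,1),\qquad G(\pm1)=G'(\pm1)=0,\qquad G''(\pm1)>0 .
\end{equation}
The model case is the Allen--Cahn potential $G(u)=(1-u^2)^2/4$. Points are written $x=(x',x_n)$.

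Cabr\'e and Sire \cite{CS}, following Cabr\'e and Sol\`a-Morales \cite{CSM} for $s=1/2$, proved that when $n=1$ there is an increasing solution $u_0$ with limits $\pm1$ at $\pm\infty$, unique up to translations. We call $u_0(e\cdot x+h)$, with $|e|=1$ and $h\in\R$, a \emph{planar layer}. They also showed that stable solutions in $\R^2$ are one-dimensional. A central question since then has been which conditions force a solution in higher dimensions to be a planar layer.

Monotonicity, as in the conjecture of De Giorgi, and stability can suffice only in low dimensions \cite{dPKW,LWW}. For $s=1$, stable solutions have recently been classified in $\R^3$ \cite{CFFFS,LLW}, and up to $\R^7$ in the preprint \cite{OAI}. For $s=1/2$ and $n=3$, see \cite{FS}. For $s<1/2$ the answer is tied to the classification of nonlocal minimal cones, and the critical dimension depends on $s$ \cite{DSTV,P,T}.

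A condition that works in all dimensions is the one in Gibbons' conjecture: $u(x',x_n)\to\pm1$ as $x_n\to\pm\infty$, uniformly in $x'$. See \cite{BBG,BHM,F} for $s=1$ and \cite{CSM,CS,FV} for $s<1$. It confines the transition to a slab, and its two halves allow one to slide from both sides. It is natural to ask if one half is enough. The closest earlier result is the following.

\begin{theorem}[\cite{HLSWW}]
Let $u$ be a nonconstant solution of $-\Delta u=u-u^3$ in $\R^n$ whose zero set is contained in a half-space. If $n\le3$, then $u$ is a planar layer. If $n\geq4$, then either $u$ is a planar layer, or it lies on one side of a planar layer and converges to it after suitable translations.
\end{theorem}

The restriction $n\le3$ matches the half-space theorem of Hoffman and Meeks \cite{HM} for minimal surfaces. That theorem fails for $n\ge4$, since the catenoid then lies in a slab. Analytically, the obstacle is that $\R^{n-1}$ carries nonconstant bounded superharmonic functions when $n\geq4$.

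The purpose of this paper is to show that, for phase transitions, the half-space theorem holds in every dimension and for every $s\in(0,1]$. As far as we know this is new for $s=1$ when $n\geq4$, and no one-sided result of this kind was available for $s<1$. We do not settle the remaining open cases of the fractional De Giorgi conjecture. What we prove is a rigidity theorem that, unlike that conjecture, has no critical dimension.

\begin{rema}{\rm
In \cite[Remark 1.3]{CS} it is asked whether there are monotone solutions connecting two solutions of the equation in $\R^{n-1}$. Corollary~\ref{profiles} below gives a negative answer, in all dimensions, whenever one of the two is a planar layer.}
\end{rema}

\section{Results}

We write $L=(-\Delta)^s$. By \eqref{G} we can fix $\delta\in(0,1/2)$ and $\kappa>0$ such that
\begin{equation}\label{wells}
G''\ge\kappa\quad\text{in }I_-:=[-1,-1+\delta]\ \text{ and in }\ I_+:=[1-\delta,1].
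\end{equation}

\subsection{The half-space theorem}

\begin{theorem}\label{main}
Let $n\ge1$, $s\in(0,1]$, and let $G$ satisfy \eqref{G}. Let $u$ be a solution of \eqref{eq} such that
\begin{equation}\label{half}
u\ge1-\delta\quad\text{in }\{x_n\ge a\}
\end{equation}
for some $a\in\R$. This holds in particular if $u\to1$ as $x_n\to+\infty$, uniformly in $x'$.

Then either $u\equiv1$, or $u(x)=u_0(x_n+h)$ for some $h\in\R$.
\end{theorem}

Replacing $u$ by $-u$ and $G$ by $G(-\,\cdot)$ gives the same statement for the well $-1$. For the model potential the hypothesis can be weakened.

\begin{coro}\label{AC}
Let $n\geq1$ and let $u$ be a nonconstant solution of $(-\Delta)^su=u-u^3$ in $\R^n$ with $|u|\le1$. Assume one of the following:

{\rm a)} $s\in(0,1]$, and $u$ is bounded below by a positive constant in some half-space;

{\rm b)} $s=1$, and $\{u=0\}$ is contained in a half-space.

\noindent Then $u$ is a planar layer.
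\end{coro}

\begin{rema}{\rm
The half-space cannot be enlarged much. For $s=1$ and $n\ge4$, Agudelo, del Pino, and Wei \cite{APW} constructed non-planar solutions whose zero set lies in $\{|x_n|\le C\log(2+|x'|)\}$.}
\end{rema}

\subsection{Ordered solutions and monotone solutions}

\begin{coro}\label{profiles}
Let $n\geq1$, $s\in(0,1]$, and let $G$ satisfy \eqref{G}.

{\rm a)} A nonconstant solution of \eqref{eq} that lies above, or below, a planar layer is a translate of that layer.

{\rm b)} If $u$ solves \eqref{eq} and $u_{x_n}>0$, then neither of the two profiles $\lim_{x_n\to\pm\infty}u$ is a planar layer of $\R^{n-1}$.
\end{coro}

In low dimensions neither of the two ordered solutions needs to be planar a priori. This is an analogue of the strong half-space theorem of \cite{HM}.

\begin{coro}\label{ordered}
Let $G(u)=(1-u^2)^2/4$. Assume that $n$ and $s$ are such that every stable solution of \eqref{eq} is $\pm1$ or a planar layer. Then any two distinct nonconstant solutions $u_1\le u_2$ are translates of the same planar layer.
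\end{coro}

The hypothesis holds for $n=2$ and $s\in(0,1)$ \cite{CS}, and for $n=3$ and $s\in\{1/2,1\}$ \cite{FS,CFFFS,LLW}. According to \cite{OAI}, it holds for $s=1$ and $n\le7$. For $s=1$ and $n\geq8$ there are ordered non-planar solutions \cite{LWW}.

\subsection{The size of a phase}

The proof of Theorem~\ref{main} uses the following property of arbitrary entire solutions. Set
\begin{equation}\label{alpha}
\alpha=\begin{cases}2s&\text{if }s<1,\\ 1&\text{if }s=1,\end{cases}
\qquad\qquad \omega=\min\{2,\,1+2s\}.
\end{equation}
Note that $\alpha<\omega$ for every $s\in(0,1]$. Given $M\geq1$, we say that a closed set $S\subset\R^d$ is \emph{$M$-thick at scale $R$} if $S\cap\overline{B_R}$ carries a probability measure $m$ with
\begin{equation}\label{frost}
m(B_r(z))\le M\,(r/R)^{d-\alpha}\qquad\text{for all }z\in\R^d\text{ and }r\ge1 .
\end{equation}

\begin{theorem}\label{thick}
Let $d\ge3$ and let $v\not\equiv-1$ be a solution of \eqref{eq} in $\R^d$. Then there are $M$ and $R_j\to\infty$ such that $\{v\ge-1+\delta\}$ is $M$-thick at every scale $R_j$.
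\end{theorem}

The role of this result is as follows. At large scales, the height of an almost flat interface is governed by an operator of order $\omega$ in $d=n-1$ variables. Such an operator does not see sets of dimension below $d-\omega$, and this is what allows the catenoid to lie in a slab. We show that an interface lying on one side of a hyperplane is a graph. If this graph escapes to $-\infty$ somewhere, then by Theorem~\ref{thick} it does so over a set of dimension at least $d-\alpha>d-\omega$. Such a set is large enough to pull the whole interface down.

\subsection{Outline of the paper}
Section 3 collects maximum principles and the known results that we use. In Section 4 we prove that the solutions in Theorem~\ref{main} are monotone. Theorem~\ref{thick} is proved in Section 5. Section 6 contains a Wiener-type estimate, uniform in the scale, for solutions lying above a planar layer. Theorem~\ref{main} and its corollaries are proved in Section 7.

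\section{Maximum principles and known results on layers}

Solutions of \eqref{eq} are smooth, with bounds on all derivatives that depend only on $n$, $s$, and $G$. This follows from \cite[Lemma 2.1]{CS} by differentiating the equation. Hence every sequence of translates of a solution has a subsequence converging in $C^2_{\rm loc}$ to a solution.

For $\Lambda>0$, the operator $(L+\Lambda)^{-1}$ acts on bounded functions by convolution with an integrable kernel $\mathcal G_\Lambda>0$. By subordination, this kernel is a superposition of centered Gaussians.

In the next lemma, either $H=\R^n$, or $H$ is an open half-space. In the second case $w$ is assumed to be odd, and $c$ even, with respect to $\partial H$.

\begin{lem}\label{mp}
Let $w$ be smooth and bounded together with all its derivatives.

{\rm a)} If $Lw+\kappa w\ge0$ at every point of $H$ where $w<0$, then $w\ge0$ in $H$.

{\rm b)} Let $w\geq0$ in $H$, $w\not\equiv0$, and $Lw+cw=0$ in $\R^n$ with $c$ bounded. Then $w>0$ in $H$. If $H$ is a half-space, the inner normal derivative of $w$ is positive on $\partial H$.
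\end{lem}

\begin{proof}
a) Suppose that $\inf_Hw<0$. A minimizing sequence stays at a positive distance from $\partial H$, since $w$ is Lipschitz and vanishes there. After translating and passing to a limit, in which $H$ may become $\R^n$, we obtain a negative minimum over $H$ at a point $x$ where $Lw+\kappa w\ge0$. But $Lw(x)\le0$. This is clear unless $s<1$ and $H$ is a half-space. In that case, with $y^*$ the reflection of $y$,
$$
Lw(x)=\int_H\big(w(x)-w(y)\big)\big(K(x-y)-K(x-y^*)\big)dy+2w(x)\int_HK(x-y^*)\,dy\le0 .
$$
Thus $Lw(x)+\kappa w(x)<0$, a contradiction.

b) For $\Lambda>\|c\|_\infty$ we have $w=\mathcal G_\Lambda*((\Lambda-c)w)$. The convolution of $(\Lambda-c)w$ with any centered Gaussian has the stated positivity properties. They are inherited by a superposition, using Fatou's lemma for the normal derivative.
\end{proof}

We apply the lemma to the difference $w=u-\tilde u$ of two solutions. By \eqref{wells}, the inequality in a) holds at every point where $w<0$ and both $u$ and $\tilde u$ lie in $I_-$, or both lie in $I_+$. By b), ordered solutions that touch coincide. In particular $|u|<1$ unless $u\equiv\pm1$.

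For $s<1$, \cite[Theorem 2.7]{CS} gives
\begin{equation}\label{decay}
C^{-1}(1+|t|)^{-1-2s}\le u_0'(t)\le C(1+|t|)^{-1-2s}.
\end{equation}

\begin{lem}\label{loglip}
There is $\Lambda_0>0$ such that $|u_0''|\le\Lambda_0u_0'$ in $\R$.
\end{lem}

\begin{proof}
If $s=1$, then $u_0''/u_0'=G'(u_0)/\sqrt{2G(u_0)}$, which is bounded by \eqref{G}.

Let $s<1$. By \cite[Corollary 3.3]{CS}, a suitable time slice $\Gamma$ of the fractional heat kernel satisfies $L\Gamma+\frac\kappa2\Gamma\geq0$ for large $|t|$, and it is comparable to $(1+|t|)^{-1-2s}$. We have $(L+G''(u_0))u_0''=-G'''(u_0)(u_0')^2$, and $(u_0')^2\le C\Gamma$ by \eqref{decay}. Hence, for $A$ large, $w=A\Gamma\pm u_0''$ is positive on a compact interval, outside of which $G''(u_0)\ge\kappa$ and $(L+G''(u_0))w\ge0$. Lemma~\ref{mp}\,a) gives $w\ge0$.
\end{proof}

We will also use the following known facts.

\begin{theorem}\label{known}
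Let $u$ be a solution of \eqref{eq} with $u_{x_n}>0$ and $\lim_{x_n\to\pm\infty}u(x',x_n)=\pm1$ for every $x'$. Then $u$ is a local minimizer of the energy, and the following hold.

{\rm a)} For every $l\in(-1,1)$ there are $c,r_0>0$ such that $u(x)>l$ implies $|\{u>0\}\cap B_r(x)|\ge cr^n$ for all $r\ge r_0$.

{\rm b)} Suppose that for all $l\in(0,1)$ and $\ep>0$, and all sufficiently large $R$, we have $u\geq l$ in $B_R\cap\{x_n\ge\ep R\}$ and $u\le-l$ in $B_R\cap\{x_n\le-\ep R\}$. Then $u$ depends on only one Euclidean variable.
\end{theorem}

Minimality is proved in \cite{AAC} for $s=1$ and in \cite[Theorem 2.11]{CS} for $s<1$. Part a) is the density estimate of Caffarelli and C\'ordoba \cite{CaCo} for $s=1$ and of Savin and Valdinoci \cite{SV} for $s<1$. Part b) is the rigidity of asymptotically flat minimizers, valid in all dimensions. It is due to Savin for $s=1$ \cite{S1}, for $1/2<s<1$ \cite{S2}, and for $s=1/2$ \cite{S3}, and to Dipierro, Serra, and Valdinoci \cite{DSV} for $s<1/2$.

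\section{Monotonicity of solutions that are close to a well in a half-space}

The methods of this section are classical; see for instance \cite{BCN,BHM,F}. For the Allen--Cahn equation with $s=1$, the first lemma is contained in \cite{HLSWW}. A \emph{horizontal} translation is a translation in $x'$.

\begin{lem}\label{slide}
Let $u\not\equiv1$ be a solution of \eqref{eq} satisfying \eqref{half}. Then there is $h\in\R$ such that $u\ge u_0(x_n+h)$ in $\R^n$, and a sequence of horizontal translates of $u$ converges locally uniformly to $u_0(x_n+h)$.
\end{lem}

\begin{proof}
Write $u^h=u_0(x_n+h)$, and take $h$ so negative that $u_0(a+h)\le-1+\delta$. At a point where $u<u^h$, both values lie in $I_+$ if $x_n\ge a$, and both lie in $I_-$ if $x_n<a$. By Lemma~\ref{mp}\,a), $u\ge u^h$. Since $u\not\equiv1$, there is a largest $h$ for which $u\geq u^h$, and we fix it.

Choose $T\ge|a|$ with $u_0(h+1-T)\le-1+\delta$. Suppose that $u-u^h$ has positive infimum in the slab $\{|x_n|\le T\}$. Then $u\ge u^{h+\ep}$ in the slab for some $\ep\in(0,1)$. At a point outside the slab where $u<u^{h+\ep}$, both values lie in $I_+$ or both lie in $I_-$. Hence $u\ge u^{h+\ep}$ in $\R^n$, against the choice of $h$.

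The infimum is therefore zero. Some limit of horizontal translates of $u$ then touches $u^h$ from above, and so coincides with it.
\end{proof}

In particular,
\begin{equation}\label{slab}
\text{a solution with $u\ge1-\delta$ outside a slab $\{|x_n|\le T\}$ is identically $1$.}
\end{equation}

\begin{propo}\label{mono}
Every solution of \eqref{eq} satisfying \eqref{half} is nondecreasing in $x_n$.
\end{propo}

\begin{proof}
Let $H_\lambda=\{x_n>\lambda\}$ and $w_\lambda(x)=u(x)-u(x',2\lambda-x_n)$. We show that $w_\lambda\ge0$ in $H_\lambda$ for every $\lambda$. If this fails for some $\lambda$, then Lemma~\ref{mp}\,a) provides a point $x\in H_\lambda$ with
\begin{equation}\label{bad}
w_\lambda(x)<0\quad\text{and}\quad u(x)<1-\delta,\qquad\text{and hence}\quad\lambda<x_n<a .
\end{equation}
So the set of $\lambda$ for which it fails is bounded above. Suppose that this set is nonempty, and let $\bar\lambda$ be its supremum. By continuity $w_{\bar\lambda}\ge0$ in $H_{\bar\lambda}$. Take $\lambda_k\to\bar\lambda$ and points $x^k$ as in \eqref{bad}.

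Translate horizontally so that $x^k=(0,t_k)$, and pass to the limit. We obtain a solution $\bar u$ satisfying \eqref{half} and a number $t\geq\bar\lambda$ with $\bar u(0,t)\le1-\delta$. The function $\bar w(x)=\bar u(x)-\bar u(x',2\bar\lambda-x_n)$ is nonnegative in $H_{\bar\lambda}$. If $t>\bar\lambda$, then $\bar w(0,t)=0$. If $t=\bar\lambda$, the mean value theorem gives $\bar w_{x_n}(0,\bar\lambda)\le0$. In both cases $\bar w\equiv0$ by Lemma~\ref{mp}\,b).

Thus $\bar u$ is even about $\{x_n=\bar\lambda\}$, and \eqref{slab} gives $\bar u\equiv1$. This contradicts $\bar u(0,t)\le1-\delta$.
\end{proof}

\section{The size of a phase. Proof of Theorem~\ref{thick}}

Let $v\not\equiv-1$ be a solution in $\R^d$, and set $Z=\{v\ge-1+\delta\}$.

For $s<1$, let $V$ be the extension of $v$ to $\R^{d+1}_+$ from \cite{CaSi}, and let $d\varpi=d_s\,y^{1-2s}dz\,dy$, with the usual normalizing constant $d_s$. For $s=1$, let $V=v$ and $d\varpi=dz$. In integrals with respect to $\varpi$, the symbol $B_r(z)$ denotes the half-ball centered at $(z,0)$ when $s<1$. In both cases $|V|\le1$, $\varpi(B_r(z))\le Cr^{d+2-2s}$, and
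\begin{equation}\label{weak}
\int\nabla V\cdot\nabla\psi\,d\varpi=-\int_{\R^d}G'(v)\psi\,dz
\end{equation}
for all compactly supported $\psi$ of finite energy. Since $G\ge0$, the quantity
\begin{equation}\label{monot}
\Phi(z,r)=r^{\alpha-d}\left\{\int_{B_r(z)}\tfrac12|\nabla V|^2d\varpi+\int_{B_r(z)}G(v)\right\}
\end{equation}
is nondecreasing in $r$. This is due to Cabr\'e and Cinti \cite{CC} for $s<1$ and to Modica \cite{M} for $s=1$.

\medskip
\noindent{\it Proof of Theorem}~\ref{thick}.
If $\limsup_{R\to\infty}R^{-d}|Z\cap B_R|>0$, it suffices to take the normalized Lebesgue measure on $Z\cap B_{R_j}$ along a suitable sequence. So we assume that
\begin{equation}\label{zero}
R^{-d}|Z\cap B_R|\to0 .
\end{equation}
In particular $v\not\equiv1$, and hence $|v|<1$. We use the measure
$$
d\nu=(1-v)\chi_Z\,dz,\qquad\text{and set}\qquad\Psi(R)=R^{\alpha-d}\nu(B_R).
$$

\smallskip
{\it Step}~1. We claim that
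\begin{equation}\label{upper}
\nu(B_r(z))\le Cr^{d-\alpha}\big(1+\Phi(z,2r)\big)\qquad\text{for all }z\text{ and all }r\geq1 .
\end{equation}
Let $\gamma:[-1,1]\to[0,1]$ be smooth, with $\gamma=0$ in $I_-$ and $\gamma=1$ in $I_+$. We have $-G'(v)\ge\kappa(1-v)$ where $v\in I_+$, and $G(v)\geq c>0$ where $|v|\le1-\delta$. Therefore
$$
(1-v)\chi_Z\le C\big(-G'(v)\gamma(v)+CG(v)\big).
$$
Let $\eta$ be a cutoff equal to $1$ in $B_r(z)$, supported in $B_{2r}(z)$, with $|\nabla\eta|\le C/r$. Taking $\psi=\gamma(V)\eta^2$ in \eqref{weak},
$$
-\int G'(v)\gamma(v)\eta^2\le C\int_{B_{2r}(z)}|\nabla V|^2d\varpi+Cr^{d-2s}.
$$
Since $\alpha\le2s$, this proves \eqref{upper}.

\smallskip
{\it Step}~2. We claim that
\begin{equation}\label{lower}
\Phi(0,R)\le C\Psi(2R)+o(1)\qquad\text{as }R\to\infty .
\end{equation}
Let $g=1+v\geq0$. Outside $Z$ we have $G'(v)\ge\kappa g$, and hence $Lg+\kappa g\le C\chi_Z$ in $\R^d$. It follows that $g\le C\,\mathcal G_\kappa*\chi_Z$. By \eqref{zero} and dominated convergence, $g(R\,\cdot)\to0$ in $L^1_{\rm loc}(\R^d)$. These functions are uniformly bounded, so for $s<1$ their extensions tend to zero pointwise. For every $s$ we deduce that
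\begin{equation}\label{small}
R^{-2}\int_{B_{2R}}(1+V)^2d\varpi=o(R^{d-2s}).
\end{equation}

Outside $Z$ we have $G'(v)g\ge\kappa g^2\ge cG(v)$. In $Z$ we have $|G'(v)|g+G(v)\le C(1-v)$. Thus
$$
G'(v)g\ge cG(v)-C(1-v)\chi_Z .
$$
Take $\psi=(1+V)\eta^2$ in \eqref{weak}, where $\eta$ is the cutoff between $B_R$ and $B_{2R}$. By the Cauchy--Schwarz inequality,
$$
\frac12\int|\nabla V|^2\eta^2d\varpi+c\int G(v)\eta^2\le C\nu(B_{2R})+2\int(1+V)^2|\nabla\eta|^2d\varpi .
$$
Together with \eqref{small}, this gives \eqref{lower}.

\smallskip
{\it Step}~3. For $R\geq1$ we have $\Phi(0,R)\ge\Phi(0,1)>0$. So \eqref{lower} gives $\Psi(R)\ge c>0$ for large $R$. On the other hand $\Psi(R)\le CR^\alpha$. Hence there is a sequence $R=R_j\to\infty$ along which $\Psi(10R)\le10^{\alpha+1}\Psi(R)$.

For such an $R$, let $|z|\le R$ and $1\le r\le2R$. By the monotonicity of \eqref{monot} and by \eqref{lower},
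$$
1+\Phi(z,2r)\le1+\Phi(z,4R)\le1+C\Phi(0,5R)\le C\big(1+\Psi(10R)\big)\le C\Psi(R).
$$
Then \eqref{upper} reads
$$
\nu(B_r(z))\le C(r/R)^{d-\alpha}\,\nu(B_R),
$$
with $C$ independent of $j$. Let $m$ be the restriction of $\nu/\nu(B_R)$ to $B_R$. We have proved \eqref{frost} for $|z|\le R$ and $r\le 2R$, and it is trivial for $r>2R$. Any other ball that meets $B_R$ is contained in a ball of twice the radius centered in $B_R$. This completes the proof. \hfill\qed

\section{A Wiener-type estimate for solutions above a planar layer}

In this section $d=n-1\ge3$, and $u$ is a solution of \eqref{eq} such that
\begin{equation}\label{contact}
u_0(x_n)\le u<1,\qquad\inf_{x'}\,u(x',0)=u_0(0).
\end{equation}
We fix $T>0$ with $u_0(1-T)\le-1+\delta$, and define the closed set
\begin{equation}\label{S}
S=\{z\in\R^d:\ u(z,-T)\ge-1+\delta\}.
\end{equation}
Over $S$, the solution is lower than $u_0$ by at least one unit of translation, in the sense that its level $-1+\delta$ is reached at a smaller height. The next result says that $S$ must be thin at infinity.

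\begin{propo}\label{wiener}
For every $M$ there is $R_0$ such that $S$ is not $M$-thick at any scale $R\ge R_0$.
\end{propo}

We compare with a Riesz potential, in the spirit of the growth lemma of Landis \cite{La}. For this we first reduce the equation to a linear inequality.

Define smooth functions $\theta\ge0$ and $\phi\in[0,1)$ by
$$
u(x)=u_0\big(x_n+\theta(x)\big),\qquad\phi=1-e^{-\Lambda_0\theta},
$$
where $\Lambda_0$ is given by Lemma~\ref{loglip}. For $\tau\geq0$ let $\mu_\tau(t)=u_0'(t+\tau)$ and
$$
A_\tau w(x)=\begin{cases}
\displaystyle\mathrm{P.V.}\int_{\R^n}\big(w(x)-w(y)\big)K(x-y)\mu_\tau(y_n)\,dy&\text{if }s<1,\\[3mm]
\displaystyle-\Delta w(x)-2\frac{\mu_\tau'(x_n)}{\mu_\tau(x_n)}\,w_{x_n}(x)&\text{if }s=1 .
\end{cases}
$$
These operators commute with horizontal translations.

\begin{lem}\label{hopfcole}
At every $x\in\R^n$ we have $A_\tau\phi(x)\ge0$ with $\tau=\theta(x)$.
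\end{lem}

\begin{proof}
Let $s<1$. The solutions $u$ and $y\mapsto u_0(y_n+\tau)$ take the same value at $x$. So do their fractional Laplacians, by the equation. Therefore
\begin{equation}\label{exact}
\mathrm{P.V.}\int\big\{u_0(y_n+\theta(x))-u_0(y_n+\theta(y))\big\}K(x-y)\,dy=0 .
\end{equation}
Lemma~\ref{loglip} gives $e^{-\Lambda_0|r|}u_0'(t)\le u_0'(t+r)\le e^{\Lambda_0|r|}u_0'(t)$. Integrating, we find for all real $t$ and $D$, of either sign,
$$
u_0(t)-u_0(t-D)\le u_0'(t)\,\frac{e^{\Lambda_0D}-1}{\Lambda_0}.
$$
Take $t=y_n+\tau$ and $D=\theta(x)-\theta(y)$. The bracket in \eqref{exact} is then at most $\Lambda_0^{-1}e^{\Lambda_0\tau}\mu_\tau(y_n)(\phi(x)-\phi(y))$, and the claim follows.

For $s=1$, let $b=(u_0''/u_0')(x_n+\theta)$. The equation becomes $\Delta\theta+b\,(2\theta_{x_n}+|\nabla\theta|^2)=0$. Hence
$$
-\Delta\phi-2b\,\phi_{x_n}=\Lambda_0e^{-\Lambda_0\theta}(\Lambda_0+b)|\nabla\theta|^2\ge0 .\qedhere
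$$
\end{proof}

Since $\alpha<\omega$, we can fix an exponent $p$ with
\begin{equation}\label{p}
0<d-\omega<p<d-\alpha .
\end{equation}
Let $\langle x'\rangle$ be a smooth function, equal to $|x'|$ for $|x'|\ge1$ and with values in $[1/2,1]$ for $|x'|\le1$. Let $\sigma$ be a smooth even function on $\R$ with $\sigma=1$ in $[0,1]$, $\sigma'<0$ in $(1,2)$, $\sigma''\ge0$ near $2$, and $\sigma=0$ in $[2,\infty)$. For $\ep\in(0,1]$ set
$$
q(x')=\langle x'\rangle^{-p},\qquad\zeta(x)=\sigma\Big(\frac{x_n}{\ep\langle x'\rangle}\Big),\qquad Q=q\,\zeta .
$$
The function $Q\ge0$ is smooth, has bounded derivatives, and tends to zero at infinity.

\begin{lem}\label{barrier}
There are $\ep\in(0,1]$ and $\rho_0$ such that $A_\tau Q(x)\le0$ whenever $|x|\ge\rho_0$ and $\tau\in[0,1]$.
\end{lem}

\begin{proof}
If $Q(x)=0$, then $x$ is a minimum point of $Q$ and the inequality is clear. So we assume that $\rho:=|x'|$ is large and $|x_n|<2\ep\rho$. We write $\mu=\mu_\tau$. All constants below are uniform in $\tau\in[0,1]$.

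\smallskip
{\it Case}~1: $s=1$. Take $\ep=1$ and $\xi=x_n/\rho$. Then
$$
\rho^{p+2}\Delta Q=p(p+2-d)\,\sigma(\xi)+(2p+3-d)\,\xi\sigma'(\xi)+(1+\xi^2)\,\sigma''(\xi),
$$
and $p(p+2-d)>0$ by \eqref{p}. We have $u_0''/u_0'\to\mp\sqrt{G''(\pm1)}$ at $\pm\infty$. Where $\sigma'(\xi)\ne0$ we have $|x_n|\geq\rho$, and so $2(\mu'/\mu)\,Q_{x_n}\ge c\rho^{-p-1}|\sigma'(\xi)|$. Altogether,
$$
-\rho^{p+2}A_\tau Q\ge p(p+2-d)\,\sigma+(c\rho-C)|\sigma'|+(1+\xi^2)\sigma'' .
$$
For $|\xi|$ below $1$ or slightly above it, the first term dominates the third. For $|\xi|$ near $2$ the third term is nonnegative. In the remaining compact range $|\sigma'|$ is bounded below, and the second term dominates when $\rho$ is large.

\smallskip
{\it Case}~2: $s<1$. By \eqref{decay} and Lemma~\ref{loglip}, $\mu(t)$ is comparable to $(1+|t|)^{-1-2s}$, $|\mu'|\le\Lambda_0\mu$, and $\int\mu=2$. We write
\begin{equation}\label{split}
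\begin{gathered}
A_\tau Q(x)=\zeta(x)\,A_\tau q(x)+J,\\
J=\mathrm{P.V.}\int\big(\zeta(x)-\zeta(y)\big)q(y')\mu(y_n)K(x-y)\,dy .
\end{gathered}
\end{equation}

{\it The term $A_\tau q$.} Let $e$ be a unit vector of $\R^d$, and for $t\ne0$ let
$$
\beta(t)=C_{n,s}\int_{\R^d}\frac{1-|e+z|^{-p}}{(|z|^2+t^2)^{(n+2s)/2}}\,dz .
$$
We claim that $\beta$ is bounded above, and that $\beta(t)\le-c_1<0$ for $0<|t|\le t_0$, for some $c_1,t_0\in(0,1)$.

The part of the integral over $|z|\geq r$ is bounded uniformly in $t$, for each fixed $r>0$. For small $r$, the mean of $1-|e+z|^{-p}$ over the sphere $|z|=r$ equals $-\frac{p(p+2-d)}{2d}r^2+O(r^4)$.

If $s\ge1/2$, then $p>d-2$ and this mean is negative. Since $\int_0r^{-2s}dr=\infty$, it follows that $\beta$ is bounded above and that $\beta(t)\to-\infty$ as $t\to0$.

If $s<1/2$, then $\beta$ is bounded. As $t\to0$ it converges to a positive multiple of
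$$
\big((-\Delta)^{\omega/2}|z|^{-p}\big)(e)=2^{\omega}\,\frac{\Gamma(\frac{p+\omega}2)\,\Gamma(\frac{d-p}2)}{\Gamma(\frac p2)\,\Gamma(\frac{d-p-\omega}2)},\qquad\omega=1+2s .
$$
This number is negative, because $-2<d-p-\omega<0$. The claim is proved.

We fix $\ep=t_0/3$. The function $q(y')-|y'|^{-p}$ is integrable and supported in the unit ball. Integrating first in $y'$ and rescaling,
$$
A_\tau q(x)=\rho^{-p-1-2s}\int_\R\beta\Big(\frac{x_n-y_n}\rho\Big)\mu(y_n)\,dy_n+O(\rho^{-d-1-2s}).
$$
For $|y_n|\le\ep\rho$ the argument of $\beta$ lies in $[-t_0,t_0]$. The remaining values of $y_n$ have $\mu$-mass $O(\rho^{-2s})$. Since $p<d$, we get for large $\rho$
\begin{equation}\label{Aq}
A_\tau q(x)\le-c_1\rho^{-p-1-2s}.
\end{equation}

{\it The term $J$.} Let $N=B_{\ep\rho/4}(x)$ and $U=\{y:|y_n|\le\ep\langle y'\rangle\}$. Note that $\zeta=1$ in $U$. We consider three regions.

In $U\setminus N$ the integrand equals $-(1-\zeta(x))q\mu K\le0$. If $\zeta(x)<1$, then $|x_n|>\ep\rho$, and for large $\rho$ the set $\{|y_n|\le1,\ |y'-x'|\le\rho/2\}$ is contained in $U\setminus N$. Hence this region contributes at most
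$$
-c\,(1-\zeta(x))\,\rho^{-p-1-2s}.
$$

Outside $U\cup N$ we use that $K(x-y)\le C(\rho+|y'|)^{-n-2s}$ and that $\int_{|y_n|>\ep\langle y'\rangle}\mu\le C\langle y'\rangle^{-2s}$. Since $p+2s<d$ by \eqref{p}, this region contributes at most
$$
C\int_{\R^d}\langle y'\rangle^{-p-2s}(\rho+|y'|)^{-d-1-2s}dy'\le C\rho^{-p-1-4s}.
$$

It remains to consider $N$. If $N\subset U$, the integrand vanishes in $N$. Otherwise $N$ contains a point with $|y_n|>3\ep\rho/4$, and hence $|y_n|\ge\ep\rho/4$ in all of $N$. There, $q\mu$ and its gradient are bounded by $C\rho^{-p-1-2s}$, while $|\nabla\zeta|\le C\rho^{-1}$ and $|D^2\zeta|\le C\rho^{-2}$. Expand $\zeta$ at $x$, and replace $q\mu$ by its value at $x$ plus an error. The linear term has zero principal value. What is left is bounded by
$$
C\rho^{-p-1-2s}\int_0^{\rho}\big(\rho^{-2}r^2+\rho^{-1}r\min\{1,r\}\big)r^{-1-2s}dr=o(\rho^{-p-1-2s}).
$$

Combining these three bounds with \eqref{split} and \eqref{Aq},
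$$
\rho^{p+1+2s}A_\tau Q(x)\le-c_1\zeta(x)-c\,(1-\zeta(x))+o(1).
$$
This is negative for large $\rho$.
\end{proof}

\noindent{\it Proof of Proposition}~\ref{wiener}.
Let $D=\{x\in\R^n:\operatorname{dist}(x,S\times\{0\})\le\rho_0\}$. We first show that there is $c_0\in(0,1)$ such that
\begin{equation}\label{obstacle}
\theta\ge c_0\quad\text{in }D .
\end{equation}
Otherwise there are $z_k\in S$ and $x^k$ with $|x^k-(z_k,0)|\le\rho_0$ and $\theta(x^k)\to0$. A limit of the translates $u(x'+z_k,x_n)$ then touches $u_0(x_n)$ from above, and so equals it. But its value at $(0,-T)$ is at least $-1+\delta>u_0(-T)$, a contradiction.

Now assume that $S$ is $M$-thick at a scale $R\geq1$, with measure $m$. Set
$$
W(x)=R^p\int Q(x'-z,x_n)\,dm(z).
$$
By \eqref{frost} and since $p<d-\alpha$, a decomposition into dyadic annuli gives
$$
0\le W\le C+CR^p\sum_{1\le2^k\le R}2^{-kp}M(2^k/R)^{d-\alpha}\le C_1 ,
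$$
where $C_1$ depends on $M$ but not on $R$. Moreover $W\to0$ at infinity, and
\begin{equation}\label{Wlow}
W(x',0)\ge2^{-p}\qquad\text{for }|x'|\le R .
\end{equation}
By Lemma~\ref{barrier}, $A_\tau W\le0$ outside $D$ for all $\tau\in[0,1]$.

Let $\eta=(1-e^{-\Lambda_0c_0})/C_1$. We claim that $\phi\ge\eta W$ in $\R^n$. Suppose not. Since $\phi\ge0$ and $W\to0$ at infinity, $\phi-\eta W$ attains a negative minimum. In the open set $\{\phi<\eta W\}$ we have $\theta<c_0<1$. By \eqref{obstacle}, this set does not meet $D$. Hence, by Lemma~\ref{hopfcole}, at each of its points
$$
A_{\theta(x)}(\phi-\eta W)(x)\ge0 .
$$
For $s<1$, this inequality at a global minimum point forces $\phi-\eta W$ to be constant. For $s=1$ the strong maximum principle gives the same conclusion. But a negative constant is impossible, since $\phi\geq0$ and $W\to0$. The claim is proved.

By \eqref{Wlow}, $\phi(x',0)\ge2^{-p}\eta$ for $|x'|\le R$, and $\eta$ does not depend on $R$. On the other hand, by \eqref{contact} there is a point $\bar x'$ with $\phi(\bar x',0)<2^{-p}\eta$. Therefore $R<|\bar x'|$. \hfill\qed

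\section{One-dimensional symmetry. Proof of Theorem~\ref{main} and its corollaries}

\noindent{\it Proof of Theorem}~\ref{main}.
A solution in $\R^n$ is also a solution in $\R^{n+k}$ that does not depend on the added variables. So we may assume that $d=n-1\ge3$. Let $u\not\equiv1$, so that $u<1$. By Lemma~\ref{slide}, after a translation in $x_n$, the solution $u$ satisfies \eqref{contact}. By Proposition~\ref{mono} it is nondecreasing in $x_n$. Let $T$ and $S$ be as in \eqref{S}.

\smallskip
{\it Step}~1: the lower profile is $-1$. The function $v(x')=\lim_{x_n\to-\infty}u(x',x_n)$ is a solution of \eqref{eq} in $\R^d$. By monotonicity,
$$
\{v\ge-1+\delta\}\subset S .
$$
If $v\not\equiv-1$, Theorem~\ref{thick} shows that $S$ is $M$-thick at arbitrarily large scales, for a fixed $M$. This contradicts Proposition~\ref{wiener}. Hence $v\equiv-1$.

Since $u\ge u_0(x_n)$, the limit of $u$ as $x_n\to+\infty$ is $1$. By Lemma~\ref{mp}\,b), $u_{x_n}>0$. So Theorem~\ref{known} applies to $u$.

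\smallskip
{\it Step}~2: $u$ is asymptotically flat. Fix $l\in(0,1)$ and $\ep\in(0,1)$. For large $R$ we have $u\ge u_0(x_n)\ge l$ in $\{x_n\ge\ep R\}$.

Suppose that, for arbitrarily large $R$, there is $x\in B_R$ with $x_n\le-\ep R$ and $u(x)>-l$. By Theorem~\ref{known}\,a), the set $\{u>0\}\cap B_{\ep R/2}(x)$ has measure at least $c(\ep R)^n$. For large $R$ it lies below $\{x_n=-T\}$. By monotonicity, its projection onto $\R^d$ is then contained in $S\cap B_{2R}$. Hence
$$
|S\cap B_{2R}|\ge c(\ep R)^d .
$$
The normalized Lebesgue measure on this set shows that $S$ is $M$-thick at scale $2R$, with $M$ independent of $R$. This again contradicts Proposition~\ref{wiener}.

\smallskip
{\it Step}~3. By Step 2 and Theorem~\ref{known}\,b), $u$ depends on a single Euclidean variable. Since $u$ takes values close to $-1$ and satisfies \eqref{half}, that variable is $x_n$. Now \eqref{contact} says that $u$ touches $u_0(x_n)$ from above, and so $u\equiv u_0(x_n)$. \hfill\qed

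\medskip
\noindent{\it Proof of Corollary}~\ref{AC}.
a) Assume that $u\ge l>0$ in $\{x_n>0\}$. Let $\bar u$ be any limit of translates of $u$ along points with $x_n\to+\infty$. Then $\bar u\ge l$ in $\R^n$. A further limit of translates attains the value $i=\inf\bar u>0$ as its minimum, and so $i-i^3\le0$. Thus $i=1$. This shows that $u\to1$ uniformly as $x_n\to+\infty$, and Theorem~\ref{main} applies.

b) After a rigid motion and possibly a change of sign, $u>0$ in $\{x_n>0\}$. Let $\varphi$ be the first Dirichlet eigenfunction of a ball $B$ with eigenvalue $1/2$, normalized by $\max\varphi=1$. Then $t\varphi$ is a subsolution for $0<t\le1/2$. If $\overline B\subset\{x_n>0\}$, increasing $t$ from $0$ and using the strong maximum principle gives $u\ge\varphi/2$ in $B$. Hence $u\ge1/2$ in a smaller half-space, and a) applies. \hfill\qed

\medskip
\noindent{\it Proof of Corollary}~\ref{profiles}.
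If $u\ge u_0(e\cdot x+h)$, then $u$ satisfies \eqref{half} in the direction $e$. If $u\le u_0(e\cdot x+h)$, we use the version of Theorem~\ref{main} for the well $-1$. This proves a).

For b), suppose that one of the profiles is a planar layer of $\R^{n-1}$. Then $u$ lies on one side of a planar layer that does not depend on $x_n$. By a), $u$ does not depend on $x_n$, which is a contradiction. \hfill\qed

\medskip
\noindent{\it Proof of Corollary}~\ref{ordered}.
By Lemma~\ref{mp}\,b), $-1<u_1<u_2<1$. Minimize the energy in $B_R$ among functions that lie between $u_1$ and $u_2$ and equal $(u_1+u_2)/2$ outside $B_R$. Since $u_1$ and $u_2$ are solutions, the usual truncation argument, as in \cite[Lemma 4.1]{CS}, shows that a minimizer $w_R$ exists and solves the equation in $B_R$. By the strong maximum principle, $u_1<w_R<u_2$ in $B_R$. Hence $w_R$ is stable in $B_R$.

A subsequence converges, as $R\to\infty$, to a stable solution $w$ in $\R^n$ with $u_1\le w\le u_2$. Since $|w|<1$, our hypothesis shows that $w$ is a planar layer. By Corollary~\ref{profiles}\,a), both $u_1$ and $u_2$ are translates of $w$. \hfill\qed

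\end{document}
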